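\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}

\begin{document}

\noindent{\Large\bfseries Heegaard genus lies in NP}

\medskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\em Abstract.}
We estimate the size of surfaces in a triangulated $3$-manifold when they are taken up to homeomorphism rather than isotopy. For incompressible surfaces and for strongly irreducible Heegaard surfaces we obtain exponential bounds, with no assumption on normal or essential tori. It follows that deciding whether a closed orientable $3$-manifold has Heegaard genus at most $g$ is in NP, and hence is NP-complete.

\section{Introduction}

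Every closed orientable $3$-manifold is a union of two handlebodies, and the least genus of their common boundary is its {\it Heegaard genus}. This invariant is notoriously hard to compute. Algorithms were found by Johannson \cite{Jo} for Haken manifolds, by Lackenby \cite{La08} for simple manifolds with boundary, and by Li \cite{Li11} for closed atoroidal manifolds; see also \cite{CGK}. Bachman, Derby-Talbot and Sedgwick \cite{BDS} proved that deciding whether the genus is at most $g$ is NP-hard. Membership in NP was left open. It is known for genus $0$ \cite{Iv,Sc11} and, through the recognition of lens spaces, for genus $1$ \cite{LS}. As far as we know, not even an exponential time algorithm was available in general. We prove the following.

\begin{theorem}\label{thm:np}
The following problem is in NP: given a triangulation of a closed connected orientable $3$-manifold $M$ and an integer $g$, decide whether $M$ has Heegaard genus at most $g$.

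The same holds for compact orientable irreducible manifolds with incompressible boundary. Deciding whether a knot, given by a diagram, has tunnel number at most $t$ is in NP.
\end{theorem}

The natural certificate is the Heegaard surface itself. By work of Rubinstein \cite{Ru} and Stocking \cite{St}, a strongly irreducible Heegaard surface can be made almost normal, and is then described by a vector of integers. But its genus does not bound these integers, because adding normal tori leaves the Euler characteristic unchanged. Such tori are the main obstacle in Li's work \cite{Li07,Li11}. Our way around them gives the following estimate.

\begin{theorem}\label{thm:main}
There is a polynomial $p$ with the following property. Let $M$ be a compact connected orientable irreducible $3$-manifold, triangulated with $n$ tetrahedra, other than $B^3$, $S^3$, $\RP^3$ or an $I$-bundle over a closed surface. Let $F$ be a strongly irreducible Heegaard surface of genus $g$. Then there is a subdivision with at most $p(n+g)$ tetrahedra, and a homeomorphism of $M$ fixed on $\partial M$, which carries $F$ to a normal surface of weight at most $2^{p(n+g)}$.
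\end{theorem}

In particular the number of such surfaces up to homeomorphism is at most exponential in a polynomial in $n+g$. This is a quantitative counterpart to the finiteness theorems of \cite{Jo,Li07}. We make no attempt to estimate the degree of $p$.

Working up to homeomorphism is also effective in dimension two. Disarlo and Parlier \cite{DP} showed that, once triangulations of a surface are taken up to homeomorphism, any two with $N$ arcs are $O(\log^2N)$ simultaneous flips apart. A simultaneous flip changes intersection numbers by a bounded factor. So even an exponentially large configuration on a surface can be put in a standard position with only exponential distortion, however complicated its isotopy class may be. We apply a related untangling theorem, proved in \cite{MSTW}, to the bases of the $I$-bundles and Seifert fibrations in which a very heavy normal surface has to accumulate. These bases may be non-orientable and have boundary.

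This suffices for incompressible surfaces. The second ingredient is that a strongly irreducible Heegaard surface, after an isotopy, becomes incompressible when a subsurface of polynomial size is drilled out of the manifold. To see this we divide each side into an $I$-bundle and a small core, as Schleimer did in \cite{Sc04}. One step is a version of Lackenby's annular simplification \cite{La09}.

\medskip
\noindent{\bf Organization.}
Section \ref{sec:prelim} collects the tools we need from normal surface theory. We treat incompressible surfaces in Section \ref{sec:incomp} and strongly irreducible splittings in Section \ref{sec:strong}. The two are combined in Section \ref{sec:general} to prove Theorem \ref{thm:np}. We end with lower bounds and some questions.

\section{Preliminaries}\label{sec:prelim}

Our $3$-manifolds are compact and orientable, and their triangulations need not be simplicial. We write $M|S$ for $M$ cut along $S$. A manifold is {\it atoroidal} if its incompressible tori are all boundary parallel.

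Throughout, $n$ bounds the number of tetrahedra and the genus we start from. A quantity is {\it small} if it is bounded by a polynomial in $n$, and {\it moderate} if it is bounded by $2^{q(n)}$ for a polynomial $q$. The polynomials in the conclusion of a statement depend only on those in its hypotheses.

A subpolyhedron has {\it size} at most $N$ if it is a subcomplex of a linear subdivision with at most $N$ simplices. A map has size at most $N$ if it is simplicial for such subdivisions. Two linear subdivisions have a common one of polynomial size, so taking an image or a composition changes sizes polynomially. The {\it weight} of a surface is the number of points in which it meets the $1$-skeleton. A normal surface of moderate weight has a representative of moderate size, and a surface of moderate size has moderate weight once in general position.

Here is the two-dimensional statement, due to Matou\v{s}ek, Sedgwick, Tancer and Wagner.

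\begin{theorem}[\cite{MSTW}]\label{thm:untangle}
Let $A$ and $B$ be two systems, each of at most $N$ disjoint simple closed curves and proper arcs, on a compact surface which need not be orientable. There is a homeomorphism $\varphi$, fixed on the boundary, such that $A$ and $\varphi(B)$ cross $O(N^4)$ times. The constant does not depend on the surface.
\end{theorem}

Consequently, {\it two triangulations of a surface with at most $N$ triangles, which agree on the boundary, are related by a homeomorphism of size polynomial in $N$ fixed on the boundary.} Indeed, delete a tiny disc around each interior vertex and apply the theorem to the two systems of edges. Their union is then a graph of polynomial size. Complete it to a triangulation and, after subdividing, draw it with straight edges in each triangle of either of the original triangulations.

\medskip
Let $F\subset M$ be a closed two-sided normal or almost normal surface. In the second case one piece is an octagon, or two normal discs joined by an unknotted tube. The surface cuts the tetrahedra into {\it regions}. A {\it block} is a product region between two parallel normal discs, and all but $O(n)$ regions are blocks.

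Let $X$ be a union of components of $M|F$, and let $\cC$ be a family of regions of $X$ which includes all those that are not blocks. Removing a thin neighborhood of $\cC$ from $X$ leaves an $I$-bundle $B(\cC)$. Its horizontal boundary $\partial_hB(\cC)$ lies in the copies of $F$, and its vertical boundary $\partial_vB(\cC)$ consists of annuli. If $\cC$ has a small number of regions, then the neighborhood, its frontier and its intersection with $F$ have small size, after an isotopy preserving each simplex. This holds whatever the weight of $F$.

\begin{lemma}\label{lem:cut}
Let $M$ have a small triangulation, and let $\cS$ be a normal surface of moderate weight consisting of a small number of tori. Then $M|\cS$ has a small triangulation for which the natural map to $M$ has moderate size. We may require that chosen boundary tori have a single vertex, and that a given curve system of small size on the rest of the boundary is normal and meets each edge at most once.
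\end{lemma}

\begin{proof}
Let $\cC$ consist of the regions which are not blocks. The base of $B(\cC)$ has a moderate number of cells, but a small number of boundary edges. It is double covered by a subsurface of two copies of $\cS$, so it has a small triangulation with the same boundary. By the consequence of Theorem \ref{thm:untangle}, we can place this triangulation on the base by a map of moderate size. Lift it to a decomposition of $B(\cC)$ into prisms, add the neighborhood of $\cC$, and triangulate.

To each chosen torus, glue a copy of $T^2\times I$ whose far end has one vertex, by a map of small size. For the curve system, subdivide so that it is a full subcomplex and push it off itself.
\end{proof}

Now let $N$ be an irreducible manifold with a small triangulation. Declare some of its incompressible boundary tori to be {\it free}, and call the rest of $\partial N$ {\it fixed}. We consider properly embedded surfaces whose boundary on the fixed part is normal and meets each edge at most once. Isotopies do not move the fixed part. A connected two-sided surface is {\it essential} if it is incompressible, is not a sphere, and is not a disc or annulus parallel into a free torus.

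This is the setting of \cite[Section 4.1]{Ma}, with the $1$-skeleton of the fixed part as boundary pattern. Essential surfaces are boundary incompressible in the sense used there. Indeed, a fixed triangle contains at most one boundary arc, and a two-sided incompressible surface which boundary compresses along a torus is a boundary parallel annulus. We use the following standard facts. ``Least weight'' always refers to the isotopy class.

\begin{itemize}
\item[(N1)] Every normal surface is a Haken sum of fundamental surfaces. These are connected and have moderate weight \cite{HLP}, so there are a moderate number of them.
\item[(N2)] Let $F=F_1+F_2$ be a nontrivial Haken sum, where $F$ is essential and of least weight. Then $F_1$ and $F_2$ are incompressible, and boundary incompressible along free tori. None of their components is a sphere, a projective plane, or a disc with boundary on a free torus. Call the sum {\it reduced} if it has the fewest double curves among decompositions of $F$ with summands isotopic to $F_1$ and $F_2$. In a reduced sum no double circle is trivial in $F$. See \cite{JO} and \cite[Section 4.1, in particular Theorem 4.1.36]{Ma}.
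\item[(N3)] A disjoint union of essential surfaces can be isotoped so that each component is normal and of least weight. This is the exchange argument of \cite{FHS,JR}.
\end{itemize}

The next two lemmas are variations on known arguments (compare \cite{Ma} and \cite{Ki,Mi,La21}). We include proofs of the forms we need.

\begin{lemma}\label{lem:summand}
Let $F=G+T$ be essential and of least weight, with $T$ a torus and $G$ nonempty. Then $T$ is not parallel to a free torus. If $F$ is closed, $G$ cannot be isotoped off $T$.
\end{lemma}

\begin{proof}
Take the sum to be reduced. Since $F$ is connected, $G\cap T\neq\emptyset$. By (N2) the double circles are homotopically nontrivial, and the pieces of $G|T$ are two-sided and incompressible.

We claim that no piece is an annulus parallel into $T$. Otherwise take an innermost one $A$, parallel to $A'\subset T$. At each circle of $\partial A$, the regular switch either joins $A$ to $A'$ or does not. If it does at both, $F$ contains a compressible torus. If it does at neither, exchanging $A$ and $A'$ contradicts that the sum is reduced. If it does at just one, push $A\cup A'$ across the product region between them. This isotopes $F$ to a surface of no greater weight with an irregular switch at the other circle, so the weight can be lowered. This proves the claim.

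Hence all pieces are boundary incompressible along $T$. If $G$ is closed, it contains a loop which crosses $T$ and meets the pieces in essential arcs. Such a loop cannot be homotoped off $T$.

Finally suppose that $T$ is parallel to a free torus $T_0$. The pieces between $T$ and $T_0$ are then spanning annuli. If all switches turn the same way, $F$ is isotopic to the lighter surface $G$. If not, two neighboring annuli are joined into a component of $F$ parallel into $T_0$. Both are impossible.
\end{proof}

\begin{lemma}\label{lem:tori}
Let $Y$ be irreducible with a small triangulation. There is a normal surface $\cS$ of moderate weight, consisting of a small number of incompressible tori, none parallel to another or to the boundary, such that $Y|\cS$ is atoroidal.
\end{lemma}

\begin{proof}
Regard all of $\partial Y$ as fixed. We add tori one at a time; by Kneser--Haken finiteness the number of steps is small. Suppose that the system $\cS$ found so far has weight at most $w$, and that $Y|\cS$ contains an incompressible torus $J$ which is not boundary parallel. By (N3) we may give all components of $\cS\cup J$ least weight.

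Following King \cite[Theorem 3]{Ki}, describe a closed normal surface disjoint from $\cS$ by its numbers of discs in the regions that are not blocks. The number of sheets is constant along each connected union of blocks, so the matching equations have a small number of unknowns and bounded coefficients. Therefore $J$ is a Haken sum of connected surfaces disjoint from $\cS$, drawn from a list of at most $m$ surfaces of weight at most $m(w+1)$. Here $m$ is moderate and independent of $\cS$.

By (N2) the summands are tori and Klein bottles. If they are distinct Klein bottles, $J$ has weight at most $m^2(w+1)$. Otherwise $J=G+T$, where $T$ is a torus on the list or the double of a Klein bottle on it. Either $T=J$, or $T$ is incompressible and cannot be isotoped off $G$, by Lemma \ref{lem:summand}. In both cases $T$ is not parallel to a component of $\cS\cup\partial Y$, so we may use it in place of $J$. Each step thus multiplies $w+1$ by a fixed moderate factor.
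\end{proof}

\section{Incompressible surfaces}\label{sec:incomp}

The goal of this section is the following estimate. We do not assume that $\partial Y$ is incompressible.

\begin{theorem}\label{thm:incomp}
Let $Y$ be a connected irreducible manifold with a small triangulation, other than a closed flat manifold. Let $R$ be a two-sided incompressible surface without spheres, with a small number of components, each of small $|\chi|$. Suppose that $\partial R$ is normal and meets each edge at most once. Then a homeomorphism of $Y$ fixed on $\partial Y$ carries $R$ to a normal surface of moderate weight.
\end{theorem}

We begin with the atoroidal case. The {\it class} of $k$ parallel curves of slope $s$ on a torus is the homology class $\pm ks$. It is moderate if it has a representative of moderate size.

\begin{lemma}\label{lem:atoroidal}
Let $N$ be irreducible and atoroidal with a small triangulation, in which all incompressible boundary tori are free and have one vertex.
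\begin{enumerate}
\item Let $F$ be essential, not a torus, with $|\chi(F)|$ small. If $N$ is not Seifert fibered, or if $\partial F$ has moderate class on each free torus, then $F$ is isotopic to a normal surface of moderate weight.
\item If $N$ is Seifert fibered, and is not a solid torus or $T^2\times I$, then the boundary slopes of its essential annuli are moderate.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $F$ least weight and write it as a sum of fundamental surfaces. We may assume there is more than one. A small number of summands meet the fixed boundary, and each has $\chi\le1$. By (N2) the others have $\chi\le0$, so a small number have $\chi<0$.

A torus summand would be incompressible, hence parallel to a free torus, which Lemma \ref{lem:summand} forbids. For the same reason no Klein bottle occurs twice. What remains are annuli and M\"obius bands, incompressible and boundary incompressible, with boundary on free tori. If there is one, $N$ is Seifert fibered \cite[Lemma 1.16]{Hat}. In that case their number is at most the weight of $\partial F$. This is moderate, because a system of essential normal curves on a one-vertex torus is determined by its class. The first statement now follows from (N1).

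For the second, decompose an essential annulus of least weight in the same way. The summands with boundary are annuli and M\"obius bands. On a given boundary torus they have the slope of a Seifert fibration of $N$, and there are at most two such slopes. A sum of curves of one slope has that slope, so some fundamental summand has the slope of our annulus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:incomp}]
Take $\cS$ from Lemma \ref{lem:tori}, and call the components of $Y|\cS$ {\it pieces}. Triangulate them by Lemma \ref{lem:cut} so that Lemma \ref{lem:atoroidal} applies. We will find a homeomorphism after which $R$ meets each torus of $\cS$ in a moderate class. Set aside the components of $R$ which are parallel into a torus of $\cS$ or an incompressible boundary torus. They can be put back in collars at the end, with moderate size.

Let $\cJ\subset\cS$ be a minimal subsystem such that each component of $Y|\cJ$ is atoroidal or Seifert fibered. Isotope $R$ to meet $\cJ$ minimally, so that it is cut into essential surfaces. If $Y$ is a solid torus or $T^2\times I$, then $\cS$ is empty. If $Y$ is a torus bundle which is not Seifert fibered, then $R$ consists of fibers. In these cases we go directly to Step 3.

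In all other cases, a Seifert component $\Sigma$ of $Y|\cJ$ with boundary either has a base orbifold of negative Euler characteristic, or is the twisted $I$-bundle $K$ over the Klein bottle. Essential surfaces in $\Sigma$ can be made vertical or horizontal \cite[Section 1.2]{Hat}. As $Y$ is not closed and flat, we may take the tori of $\cS$ inside $\Sigma$ to be vertical.

The fiber slope on each of these tori, and on $\partial\Sigma$, is moderate. This follows from Lemma \ref{lem:atoroidal}(2) unless a piece is $T^2\times I$. In that case $Y$ is a torus bundle, and the fiber is the eigendirection of a moderate monodromy matrix other than $\pm\mathrm{Id}$.

If $\Sigma\ne K$ and $R\cap\Sigma$ is horizontal, the base has orbifold Euler characteristic at most $-1/42$. So the degree $d$ of $R\cap\Sigma$ over the base is at most $42|\chi(R\cap\Sigma)|$, which is small.

\medskip
\noindent{\it Step 1: the tori of $\cJ$.}
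A component of $Y|\cJ$ which is not Seifert fibered is a piece. It has no essential annulus between free tori, so $R$ meets it in a small number of components. By Lemma \ref{lem:atoroidal}(1), the classes of $R$ on its boundary tori are moderate.

Now consider a torus of $\cJ$ with Seifert components on both sides, and let $c$ be the class of $R$ on it. Each side provides a moderate fiber slope $f$ with $|c\cdot f|$ small. Indeed this number is $0$ or $d$, and for $K$ we choose the fibration in which the annuli $R\cap K$ are vertical. The two slopes are different by minimality of $\cJ$, so $c$ is moderate.

\medskip
\noindent{\it Step 2: the tori inside a Seifert component $\Sigma$.}
The classes on $\partial\Sigma$ are now moderate. Suppose first that $R\cap\Sigma$ is vertical. Remove from the base a disc around each cone point, and one further disc. In the remaining surface, $R\cap\Sigma$ and $\cS\cap\Sigma$ project to two systems of a moderate number of arcs and curves. Apply Theorem \ref{thm:untangle}. The circle bundle over this surface has a section, so the resulting homeomorphism lifts to one of $\Sigma$ fixed on $\partial\Sigma$. Afterwards $R$ meets $\cS\cap\Sigma$ in a moderate number of fibers. Pushing away annuli parallel into $\cS$ only lowers this number.

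Suppose next that $R\cap\Sigma$ is horizontal. On each torus $T_e$ bounding a piece of $\Sigma$, choose a moderate basis $s_e,f_e$ of homology with $f_e$ the fiber. Write the class of $R$ as $d\,s_e+t_ef_e$.

Consider a piece $N$ with planar base. Orient its base and its fiber $f$, and let $\epsilon_e=\pm1$ be such that $\epsilon_es_e$ projects to the oriented boundary. In $H_1(N;\mathbb Q)$ we have $f\ne0$, $f_e=\pm f$ and $\sum\epsilon_es_e=r_Nf$, where the sum is over the boundary components of $N$. By Cramer's rule $|r_N|$ is moderate. Since the boundary of $R\cap N$ is null-homologous,
\[
\sum\epsilon_e\,t_e\,f_e=-d\,r_N\,f .
\]
This is a linear equation in the $t_e$ with bounded integer coefficients and moderate right-hand side. The only other possible base is a M\"obius band without cone points. There the horizontal surfaces are annuli, so $t_e$ is already moderate by Lemma \ref{lem:atoroidal}(2). We regard these $t_e$, and those on $\partial\Sigma$, as constants, and the others as unknowns.

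Let $u=(u_e)$ be an integer solution of the associated homogeneous system, with $u_e=0$ where $t_e$ is a constant. On each planar base there is then a map to the circle whose degrees on the boundary are the numbers $\pm u_e$ in the corresponding equation, since these sum to zero. Take it linear on the boundary and constant near cone points, and rotate the fibers by it. These rotations fit together into a homeomorphism of $\Sigma$, fixed on $\partial\Sigma$, which sends $s_e$ to $s_e+u_ef_e$. It replaces $t$ by $t+du$.

Our system has a moderate real solution, and its kernel is spanned by moderate integer vectors. So we can choose $u$ to make $t+du$ moderate.

\medskip
\noindent{\it Step 3: assembling the pieces.}
Now $R$ meets each piece in a moderate number of essential surfaces, each with small $|\chi|$ and moderate boundary classes. By Lemma \ref{lem:atoroidal}(1) and (N3), an isotopy of the piece makes their union moderate. By Lemma \ref{lem:cut} it is then moderate in $Y$.

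These isotopies move the free tori, so we extend them over collars $T\times I$. In a collar, $R$ consists of spanning annuli joining two isotopic curve systems of moderate size. There is a system of annuli of moderate size with the same boundary and the same pairing of boundary curves: take the trace of an isotopy which removes the bigons one at a time, and then shifts the parallel curves cyclically. Two systems of spanning annuli with the same boundary and pairing differ by a homeomorphism of $T\times I$ fixed on its boundary. After applying these homeomorphisms, $R$ has moderate size.

Finally we normalize $R$ relative to its boundary, which does not increase its weight.
\end{proof}

\section{Strongly irreducible splittings}\label{sec:strong}

Let $M=H_1\cup_FH_2$ be as in Theorem \ref{thm:main}, where $H_1$ and $H_2$ are compression bodies. A {\it meridian} of $H_i$ is an essential simple closed curve on $F$ which bounds a disc in $H_i$. By Dehn's lemma it is enough that it be null-homotopic there. Strong irreducibility means that both sides have meridians, and that every meridian of $H_1$ meets every meridian of $H_2$. By \cite{St} we may assume that $F$ is almost normal. We have no bound on its weight.

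Let $B_1\subset H_1$ be the $I$-bundle obtained by removing the regions which are not blocks. Let $B_2\subset H_2$ be obtained by removing the regions which are not blocks, and also those which share a piece of $F$ with a region removed from $H_1$. We use a slightly thicker neighborhood for $B_2$, so that $\partial_hB_2$ lies in the interior of $\partial_hB_1$. Both $F\setminus\partial_hB_2$ and $\partial_vB_2$ have small size.

\begin{lemma}\label{lem:planar}
Let $\gamma\subset\partial_hB_2$ be a simple closed curve which is null-homotopic in $H_1$. Then $\gamma$ cuts off a planar subsurface of $\partial_hB_2$ whose other boundary circles are boundary circles of $\partial_hB_2$ and are null-homotopic in $H_1$.
\end{lemma}

\begin{proof}
Let $D\subset H_1$ be a disc bounded by $\gamma$, transverse to $\partial_vB_1$. Each circle of $D\cap\partial_vB_1$ is either trivial in its annulus, or is the core of an annulus which is null-homotopic in $H_1$. The component of $D\cap B_1$ containing $\gamma$ shows that $\gamma$ lies in the normal closure of such cores in the fundamental group of its component of $B_1$.

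Cap off the corresponding boundary circles of the base of $B_1$, and their preimages in its double cover $\partial_hB_1$. Then $\gamma$ is null-homotopic in the capped base, hence in the capped cover, and so bounds a disc there. Removing the caps from this disc leaves a planar surface $P\subset\partial_hB_1$, all of whose loops are null-homotopic in $H_1$. The component of $P\cap\partial_hB_2$ adjacent to $\gamma$ is as required.
\end{proof}

The next lemma is the heart of the argument.

\begin{lemma}\label{lem:core}
After an isotopy, $F$ contains a subsurface $G$ of small size such that $F\setminus G$ contains no meridian of either side.
\end{lemma}

\begin{proof}
Suppose that $\partial_hB_2$ contains no meridian of $H_1$, and that the same holds when the roles of $H_1$ and $H_2$ are exchanged in the construction. Then we take for $G$ a neighborhood of the union of the two small complementary subsurfaces.

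So by symmetry we may suppose that $\partial_hB_2$ contains a meridian of $H_1$. By Lemma \ref{lem:planar}, one of its boundary circles is such a meridian. By strong irreducibility, none of its boundary circles is a meridian of $H_2$. In particular, if one boundary circle of an annulus of $\partial_vB_2$ is trivial in $F$, so is the other. Call such an annulus {\it trivial}. Call an annulus of $\partial_vB_2$ {\it meridional} if one of its boundary circles is a meridian of $H_1$. Call the others {\it solid}; neither boundary circle of a solid annulus is null-homotopic in $H_1$.

\medskip
\noindent{\it Step 1: moving the meridional annuli into $F$.}
A meridional annulus $V$ is incompressible in $H_2$, so it boundary compresses to a disc disjoint from $V$. By strong irreducibility this disc is inessential. Hence $V$ is parallel into $F$, across a solid torus $W_V$, and both its boundary circles are meridians of $H_1$.

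Any two of these solid tori are disjoint or nested. Otherwise they would cover $H_2$, which would be a solid torus having a meridian of $H_1$ as longitude, and $M$ would be $S^3$. Isotope $F$ across the maximal ones, transferring them from $H_2$ to $H_1$, and discard the components of $B_2$ they contain. We keep the same notation. The surface $F\setminus\partial_hB_2$ is still small, as it has only gained annuli of the old $\partial_vB_2$. Every meridional annulus of a remaining component now lies in $F$. Lemma \ref{lem:planar} still applies, since the new $H_1$ deformation retracts to the old one.

Each of these meridional annuli is the side $\partial D^2\times I$ of a tube $D^2\times I\subset H_1$, and we can take the tubes disjoint. Let $Z$ be the union of $H_2$ with the tubes, and let $\widehat B\subset Z$ be the union of $B_2$ with the tubes. Then $\widehat B$ is an $I$-bundle in which the tubes are vertical. The closure of $M\setminus Z$ is $H_1$ cut along discs.

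\medskip
\noindent{\it Step 2: a component of $B_2$ with a meridional annulus also has a solid one.}
Suppose that a component $B$ has only meridional and trivial annuli, and at least one is meridional. Each component of $\partial_hB$ then has an essential boundary circle. So the two discs of $F$ bounded by a trivial annulus lie outside $\partial_hB$, and together with the annulus they bound a ball in $H_2$. The $I$-bundle structure extends over these balls. It follows that $H_2$ is the union of $B$ and the balls, and that $Z$ is an $I$-bundle over a closed surface.

By Lemma \ref{lem:planar}, a simple closed curve on $\partial Z$ which is null-homotopic outside $Z$ is trivial on $\partial Z$. So the compression bodies outside $Z$ are products or balls. Then $M$ is an $I$-bundle over a closed surface, $S^3$ or $\RP^3$, which we have excluded.

\medskip
\noindent{\it Step 3: sliding the tubes.}
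In each component of $\widehat B$ which contains tubes, choose a solid annulus and a thin fibered collar of it. The tubes lie over discs in the base. Slide these discs into the collar, so that the tubes become thin vertical tubes of small total size. This extends to an ambient isotopy preserving $Z$, which takes $F$ to a surface $F'$ with sides $H_1'$ and $H_2'$.

Let $B'$ be $\widehat B$ with the collars removed, and let $G$ be the closure of $F'\setminus\partial_hB'$. It consists of part of $F\setminus\partial_hB_2$, the punctured horizontal boundaries of the collars, and the sides of the new tubes. So it has small size. It contains a meridian of $H_1'$, either on a new tube or on an annulus moved into $F$ in Step 1. Hence $\partial_hB'$ contains no meridian of $H_2'$.

Finally let $\gamma\subset\partial_hB'$ be a simple closed curve which is null-homotopic in $H_1'$. As $H_1'$ is obtained from the closure of $M\setminus Z$ by adding $1$-handles, $\gamma$ is null-homotopic outside $Z$, and hence in $H_1$. Push $\gamma$ off the ends of the old tubes and apply Lemma \ref{lem:planar}. The meridional circles are capped off in $\partial_hB'$, and the solid ones are not null-homotopic in $H_1$. So $\gamma$ cuts off a planar subsurface of $\partial_hB'$ whose other boundary circles are trivial in $F'$. Therefore $\gamma$ is trivial in $F'$, and is not a meridian.
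\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $G$ from Lemma \ref{lem:core}, and discard its components which lie in discs of $F$. Each of them lies in a disc bounded by one of its own boundary circles, and curves can be pushed out of the outermost such discs. So $F\setminus G$ still contains no meridian. In particular $G$ is not empty. Moreover, a curve which is essential in $F\setminus G$ is now essential in $F$.

Let $Y$ be the complement in $M$ of an open regular neighborhood of $G$, and let $R=F\cap Y$. There is a small subdivision in which $Y$ is a subcomplex, and in which the part of $F$ outside $Y$ is normal and meets each edge at most once.

A compressing disc for $R$ in $Y$ would give a meridian disjoint from $G$, so $R$ is incompressible. Since $Y|R$ is homeomorphic to $H_1\sqcup H_2$, which is irreducible, $Y$ is irreducible too. Every component of $Y$ has boundary. The number of components of $R$ and their Euler characteristics are bounded in terms of $g$ and the number of circles of $\partial G$, and so are small.

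Apply Theorem \ref{thm:incomp} to each component of $Y$, and extend the homeomorphisms by the identity over the neighborhood of $G$.
\end{proof}

\section{General splittings}\label{sec:general}

A splitting of minimal genus need not be strongly irreducible, but it is assembled from the two kinds of surface we have treated.

A {\it decomposition} of a connected manifold $M$ consists of a closed two-sided surface $S$ without spheres, a numbering $M_1,\dots,M_r$ of the components of $M|S$, and a Heegaard splitting $M_j=H_1^j\cup_{F_j}H_2^j$ of each. We require that every component of $S$ lies between some $H_2^i$ and some $H_1^j$ with $i<j$. The {\it genus} $h$ of the decomposition is defined by
\[
2-2h=\sum_j\chi(F_j)-\chi(S).
\]
Amalgamation turns a decomposition into a Heegaard splitting of genus $h$. Conversely, let $M$ be irreducible with incompressible (possibly empty) boundary, other than $B^3$, $S^3$ or a product, and let $h$ be its Heegaard genus. Then $M$ has a decomposition of genus $h$ in which $S$ is incompressible and each $F_j$ is strongly irreducible. It has at most $h$ pieces, and each $F_j$ has genus at most $h$. These facts are due to Scharlemann and Thompson \cite{ST}, building on Casson and Gordon \cite{CG}; see also \cite{La08}.

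To verify a decomposition we use two known tools.
\begin{itemize}
\item[(C1)] Given a two-sided normal surface by its coordinates in binary, its components and their topological types can be found in polynomial time \cite{AHT}. If the number of components and their Euler characteristics are small, one can also construct in polynomial time a triangulation of the cut manifold, keeping track of where its boundary components come from (\cite[Section 9]{La21}; see also \cite{HH}).
\item[(C2)] Recognizing $S^3$, $B^3$, $\RP^3$ and handlebodies is in NP \cite{Iv,Sc11}. So is recognizing the product of a closed surface with an interval \cite[Section 12]{La21}.
\end{itemize}
These give three further certificates. A twisted $I$-bundle is certified by a double cover which is a product \cite[Chapter 10]{He}. A subdivision of a simplicial triangulation is certified by listing the subcomplex lying in each old simplex, and checking that it is a ball with the correct boundary. A compression body is certified by a system of normal discs, with boundary on the positive boundary, which cuts it into balls and collars of the negative boundary. Such a system exists with moderate weight, since a complete system of compressing discs can be found among the vertex surfaces \cite[Section 6]{JT}.

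\begin{proof}[Proof of Theorem \ref{thm:np}]
A manifold with $n$ tetrahedra has Heegaard genus $O(n)$, so we may assume that $g$ is small. The manifolds $B^3$, $S^3$ and $\RP^3$ are covered by (C2).

Suppose first that $M$ is irreducible with incompressible boundary. The certificate describes a decomposition of genus at most $g$. It begins with the normal coordinates of $S$, from which the verifier constructs small simplicial triangulations of the pieces $M_j$ by (C1). It then gives the numbering, assigns each boundary component of each piece to a side, and supplies for each piece one of the following.
\begin{enumerate}
\item A small subdivision, the coordinates of a normal surface $F_j$ of moderate weight, and certificates that $F_j$ cuts $M_j$ into two compression bodies with the assigned negative boundaries.
\item A certificate that $M_j$ is an $I$-bundle over a closed surface. If $M_j$ is a product whose ends are assigned to different sides, $F_j$ is understood to be a level surface. Otherwise it is a copy of $\partial M_j$ tubed along a fiber, with $\chi(F_j)=\chi(\partial M_j)-2$.
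\end{enumerate}
The verifier checks these data and the ordering condition, and computes the genus. Cutting is nested at most three deep, so this takes polynomial time. By amalgamation, it accepts only if the Heegaard genus is at most $g$.

Conversely, suppose that the Heegaard genus is at most $g$, and take a decomposition as in \cite{ST}. (A product is covered by the second option with $S=\emptyset$.) If $M$ is not closed and flat, Theorem \ref{thm:incomp} gives a homeomorphism which makes $S$ normal of moderate weight, and we apply it to the whole decomposition. The pieces are irreducible. In a piece which is not an $I$-bundle, Theorem \ref{thm:main}, applied to the triangulation that the verifier constructs, provides the first option. In an $I$-bundle we use the second option, which does not decrease $\chi(F_j)$.

There are six closed orientable flat manifolds. Four of them have Heegaard genus two: three are Seifert fibered over the sphere with three exceptional fibers, and the fourth is the double branched cover of the Borromean rings. An irreducible splitting of genus two of a closed manifold is strongly irreducible, so here $S=\emptyset$ and only Theorem \ref{thm:main} is needed. The other two are the torus bundles with monodromy $\pm\mathrm{Id}$. Their first homology with $\mathbb Z/2$ coefficients has rank three, and two parallel fibers give a decomposition of genus three by the second option. To find a fiber of moderate weight, take the surface dual to a moderate integral cocycle with nonzero class, compress it, and keep a nonseparating component.

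Now let $M$ be any closed manifold. It has a maximal system of disjoint normal spheres, no two normally parallel, with a small number of components and moderate weight \cite[Section 4]{Ki}. Cutting along it and capping off gives irreducible manifolds. Then $M$ is their connected sum with $b$ copies of $S^1\times S^2$, where $b$ is the first Betti number of the dual graph. Heegaard genus is additive under connected sum \cite{Hak}. So the coordinates of the spheres, followed by a certificate for each summand, form a certificate for $M$.

Finally, a triangulation of a knot exterior can be built from a diagram in polynomial time \cite{HLP}. The exterior is a solid torus, which is covered by (C2), or is irreducible with incompressible boundary. Its Heegaard genus exceeds the tunnel number by one.
\end{proof}

\section{Lower bounds and further questions}

Together with the hardness result of \cite{BDS}, Theorem \ref{thm:np} shows that the Heegaard genus problem is NP-complete. Trying all certificates computes the genus in time $2^{n^{O(1)}}$. Lower bounds on the genus cannot have short certificates in general unless $\mathrm{NP}=\mathrm{coNP}$.

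The form of Theorem \ref{thm:incomp} is essentially forced. The spanning discs of Hass, Snoeyink and Thurston \cite{HST} show that exponential weight can be necessary. Homeomorphism cannot be replaced by isotopy, since the product of a circle with a surface of genus two contains infinitely many isotopy classes of incompressible tori. We do not know the right exponent in Theorems \ref{thm:main} and \ref{thm:incomp}, and it would be interesting to know whether it is linear in $n$.

Our argument uses closed Heegaard surfaces. A version of Lemma \ref{lem:core} for bridge surfaces might show that the bridge number of a knot can be certified in the same way. Also, Theorem \ref{thm:main} yields a list of exponential length containing every strongly irreducible splitting of given genus up to homeomorphism, but the list may have repetitions. We do not know whether the equivalence of two given splittings has a short certificate.

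\end{document}
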